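\documentclass[reqno,12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[hidelinks]{hyperref}

\let\phi\varphi
\let\epsilon\varepsilon
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Id}{\operatorname{Id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newcommand{\step}[2]{\vspace{3mm}\noindent\textbf{Step #1:} \textsl{#2}\par\nopagebreak}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
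\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[Homeomorphisms that are not limits of diffeomorphisms]
{Sobolev homeomorphisms with positive Jacobian need not be strong limits of diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Ball--Evans problem, limits of Sobolev homeomorphisms, Gauss map}
\subjclass[2020]{46E35, 57N35}

\begin{abstract}
We show that the Ball--Evans approximation problem has a negative answer for
exponents up to about $2n/3$, well above the value $\lfloor n/2\rfloor$ past
which linking numbers fix the sign of the Jacobian. The reason is a new
$\Z_2$-valued obstruction.

Let $n=8$ or $n\geq10$ and let
$\lceil\frac n2\rceil<p<\lfloor\frac{2n-1}3\rfloor$. We construct a
homeomorphism $f\in W^{1,p}$ of a ball, equal to the identity near the boundary
and with $J_f>0$ a.e., which is a uniform and a weak $W^{1,p}$ limit of
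diffeomorphisms. It is not a strong limit of diffeomorphisms, nor of any
homeomorphisms that are differentiable a.e.
\end{abstract}

\maketitle

\section{Introduction}

A deformation of an elastic body $\Omega\subset\R^n$ should be one to one and
should preserve orientation. One way to build this into a variational model is
to start from smooth invertible deformations and to admit their limits in a
Sobolev space. It is then important to know which mappings are obtained. The
Ball--Evans problem \cite{Ball} asks whether every homeomorphism in $W^{1,p}$ is
a strong limit of diffeomorphisms or of piecewise affine homeomorphisms.
Minimizing sequences converge only weakly, so one also wants to know whether the
weak and the strong closures of diffeomorphisms coincide.

In the plane the Ball--Evans problem was solved positively by Iwaniec, Kovalev
and Onninen \cite{IKO} and by Hencl and Pratelli \cite{HP}. The equality of the
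two closures, under suitable boundary conditions, is due to Iwaniec and Onninen
\cite{IO} and to De Philippis and Pratelli \cite{DPP}. A positive solution of the
Ball--Evans problem for $n=3$ and all $1\le p<\infty$ is given in the recent
preprints \cite{OA}. For $n=3$ and $p=2$ the weak and the strong closures of
homeomorphisms differ \cite{DHM}, by a mechanism tied to the exponent $p=n-1$.

In higher dimensions the theory has been organized around the exponent
$\lfloor n/2\rfloor$. For $n\geq4$ and $p<\lfloor n/2\rfloor$, Hencl and Vejnar
\cite{HV} and Campbell, Hencl and Tengvall \cite{CHT} constructed $W^{1,p}$
homeomorphisms whose Jacobian changes sign, and such maps cannot be approximated.
For $p>\lfloor n/2\rfloor$ the linking number excludes this. The Jacobian of a
sense preserving homeomorphism is then nonnegative \cite{HM} (see \cite{GH} for
the borderline case), and this passes to weak limits \cite{HO}. In the same range
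Bouchala, Hencl and Zhu \cite{BHZ} proved that weak limits of homeomorphisms with
$J_f>0$ a.e.\ are injective a.e.

It is natural to ask whether any obstruction survives once the linking number is
under control. Hencl \cite[Open problems 3 and 8]{Hsurvey} asks for a
counterexample to the Ball--Evans problem with $p\geq\lfloor n/2\rfloor$, and
whether the two closures of diffeomorphisms agree for $n\geq3$. We give such a
counterexample, and it also separates the two closures.

\begin{theorem}\label{main}
Let $n=8$ or $n\geq10$, let
$$
\left\lceil\frac n2\right\rceil<p<\left\lfloor\frac{2n-1}3\right\rfloor,
$$
and let $\Omega\subset\R^n$ be a bounded domain, for instance a ball. There is a
homeomorphism $f$ of $\Omega$ onto itself, equal to the identity outside a
compact set, with the following properties.
\begin{enumerate}[\rm(i)]
\item $f\in W^{1,p}(\Omega,\R^n)$ and $J_f>0$ a.e. Moreover, $f$ is locally
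bi-Lipschitz outside a Cantor set, which it fixes pointwise.
\item There are $C^\infty$ diffeomorphisms of $\Omega$, equal to the identity
outside a fixed compact set, that converge to $f$ uniformly and weakly in
$W^{1,p}$.
\item If $q>\lceil n/2\rceil$, then no sequence of a.e.\ differentiable
homeomorphisms $g_j\colon\Omega\to\R^n$ converges to $f$ strongly in
$W^{1,q}_{\rm loc}(\Omega,\R^n)$.
\end{enumerate}
\end{theorem}

No condition is placed on the boundary values or on the images of the $g_j$.
Part (iii) covers diffeomorphisms, piecewise affine homeomorphisms, and all
homeomorphisms in $W^{1,s}_{\rm loc}$ with $s>n-1$
(see \cite[Corollary 2.25]{HK}). The failure of approximation is in fact typical.

\begin{corollary}\label{generic}
For $n$, $p$ and $\Omega$ as above, the strong limits of diffeomorphisms form a
closed nowhere dense subset of the space of homeomorphisms in
$W^{1,p}(\Omega,\R^n)$, taken with the norm topology.
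\end{corollary}

The smallest case is $n=8$, $4<p<5$. The theorem says nothing about $n\leq7$,
$n=9$ or $p\geq\lfloor\frac{2n-1}3\rfloor$. We do not know whether approximation
becomes possible again for $p$ larger than about $2n/3$.

We now outline the proof. The linking number is the degree of the Gauss map
$(g(x)-g(y))/|g(x)-g(y)|$. We use more of this map, namely the fact that it
changes sign when $x$ and $y$ are exchanged. Evaluated on a suitable sphere of
pairs $(x,y)$ around a point $a$, it becomes an odd self-map of $\Sph^{n-1}$,
which tends to the map induced by $Dg(a)$ as the sphere shrinks. Moving the
sphere from $a$ to $b$, we get a path of odd maps between two linear maps. For a
diffeomorphism this path can be deformed to a path of linear maps. This property
is stable under strong convergence when $p>\lceil n/2\rceil$, because the points
$x,y$ can be taken from sets of dimension $\lceil n/2\rceil$.

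There is, however, a loop of odd maps which does not come from linear maps. It
consists of two antipodal copies of the Hopf map, and these cancel if the
symmetry is forgotten. For $2n\geq3k+4$ we realize this loop by a bi-Lipschitz
isotopy of $\R^n$ which returns every point of a $k$-dimensional Menger compactum
to its place. From it we build a homeomorphism in $W^{1,p}$, $p<k+1$, whose
derivative is the identity a.e.\ on a Cantor set of positive measure, but which
is joined to the identity outside by the nontrivial loop.

Several ideas are borrowed. The use of Sobolev embeddings on sets of about half
the dimension comes from \cite{HM,BHZ}. Moving points along a generic direction
relative to a thin Cantor set, and then passing to a Cantor set of positive
measure, is the strategy of \cite{HV,CHT}. Squeezing onto a skeleton is a
standard device for Sobolev maps into manifolds, see e.g.\ \cite{HL}. The
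equivariant Gauss map and the range $2n\geq3k+4$ belong to the Haefliger--Weber
theory of embeddings \cite{Weber,Sko}, although we use none of its theorems. The
homotopy of spaces of odd maps was determined by Becker and Schultz \cite{BS}.

\section{Preliminaries}

By a homeomorphism we mean a homeomorphism onto its image. We write $[z]=z/|z|$
for $z\neq0$. Throughout the paper $n$ and $p$ are as in Theorem \ref{main} and
$$
m:=\left\lceil\tfrac n2\right\rceil,\qquad
k:=\left\lfloor\tfrac{2n-1}3\right\rfloor-1 .
$$
Thus
\begin{equation}\label{numbers}
m\leq k,\qquad m<p<k+1,\qquad 2n-3k\geq4,\qquad m+2\leq n-1 .
\end{equation}

Take three vectors in $\R^n$ whose $3n$ coordinates are positive and
algebraically independent. Let $V$ be their span and let $v$ be the first of
them, normalized to unit length. Then
\begin{enumerate}[(V1)]
\item the coordinates of $v$ are positive and distinct;
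\item a vector in $V$ with three vanishing coordinates is zero;
\item the projection of $V$ to any four coordinates contains no nonzero vector
with entries in $\{-1,0,1\}$.
\end{enumerate}
We denote by $\pi$ the orthogonal projection onto $V^\perp$, and we put
$$
z^\perp:=z-\langle z,v\rangle v,\qquad
\cC(\epsilon):=\{z\neq0:\ |z^\perp|\leq\epsilon|z|\}.
$$
The letter $C$ stands for constants that depend only on $n,p,v,V$.

\subsection{Gauss maps}
Let $\G$ be the space of continuous odd maps $\Sph^{n-1}\to\Sph^{n-1}$ with the
uniform topology. We extend its elements to $\R^n\setminus\{0\}$ so that they are
constant on rays. An invertible matrix $A$ gives the element
$[A]\colon z\mapsto[Az]$, and these elements form a subspace
$\cL\cong GL(n)/\R_+$. The set
$$
\cU:=\{u\in\G:\ \langle u(z),z\rangle>0\text{ for all }z\}
$$
is a contractible neighborhood of the identity.

The following map is a form of the van Kampen--Flores construction, see
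\cite[Chapter 5]{Mat}. Fix vectors $\ell_0,\dots,\ell_n$ which span $\R^n$ and
have sum zero. Each $z\in\R^n$ can be written in exactly one way as
$z=\sum\alpha_i\ell_i$ with the median of $\alpha_0,\dots,\alpha_n$ equal to
zero. (The median of an even number of values is the mean of the two middle
ones.) Put $\phi(z):=\sum\max\{\alpha_i,0\}\ell_i$. Then $\phi$ is continuous and
positively homogeneous, and
\begin{equation}\label{phi}
\phi(z)-\phi(-z)=z .
\end{equation}
At most $m$ of the $\alpha_i$ are positive. Hence $\phi$ takes values in the
union $Y$ of the $m$-dimensional subspaces spanned by $m$ of the vectors
$\ell_i$. The set
$$
\Sigma:=\{z:\ \max\{|\phi(z)|,|\phi(-z)|\}=1\}
$$
is symmetric, and we identify it with $\Sph^{n-1}$ by radial projection. If
$\Theta\colon\Sigma\to\R^n$ is continuous and $\Theta(z)\neq\Theta(-z)$ for all
$z$, we define its \emph{Gauss map} $G(\Theta)\in\G$ by
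$$
G(\Theta)(z):=[\Theta(z)-\Theta(-z)].
$$

Let $\Omega$ be open and convex and let $g\colon\Omega\to\R^n$ be a
homeomorphism. A \emph{probe} is a continuous map $\Phi\colon\Sigma\to\Omega$ with
$\langle\Phi(z)-\Phi(-z),z\rangle>0$ for all $z$. Probes form a convex set, and
$a+r\phi$ is a probe for $a\in\Omega$ and small $r>0$. We call $a$ a
\emph{regular point} of $g$ if there is an invertible matrix $A$ such that
$$
g(a+y)=g(a)+Ay+o(|y|)\qquad\text{as }y\to0,\ y\in Y.
$$
In this case $G(g\circ(a+r\phi))\to[A]$ as $r\to0$, by \eqref{phi}.

\begin{definition}
Let $a,b$ be regular points of $g$. Choose a path of probes $\Phi_s$, $0<s<1$,
which has the form $a+r_s\phi$ near $s=0$ and $b+r_s\phi$ near $s=1$, with
$r_s\to0$ at both ends. Then $s\mapsto G(g\circ\Phi_s)$ extends to a path
$\gamma_g(a,b)$ in $\G$ with endpoints in $\cL$. We say that $g$ is
\emph{twisted between $a$ and $b$} if this path is not homotopic, with fixed
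endpoints, to a path in $\cL$.
\end{definition}

By convexity the choice of $\Phi_s$ does not matter. We get the same notion if
the endpoints are allowed to move in $\cL$ during the homotopy.

\begin{lemma}\label{untwisted}
If $g$ is differentiable at the regular points $a$ and $b$, then $g$ is not
twisted between them.
\end{lemma}

\begin{proof}
Take $\Phi_s=a_s+r_s\phi$, where $a_s$ runs from $a$ to $b$ and
$B(a_s,2r_s)\subset\Omega$. If $g$ is a diffeomorphism, we let all $r_s$ tend to
zero and obtain the path $[Dg(a_s)]$.

In general we use two classical theorems. Let $\mathrm{Emb}$ be the space of
topological embeddings $(\R^n,0)\to(\R^n,0)$ with the compact-open topology, and
let $\mathrm{TOP}(n)$ be the subspace of the surjective ones. The inclusion
$\mathrm{TOP}(n)\subset\mathrm{Emb}$ is a weak homotopy equivalence \cite{Kister},
and the pair $(\mathrm{TOP}(n),O(n))$ is $2$-connected for $n\geq5$
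\cite[Essay V, \S5]{KS}. So every path in $\mathrm{Emb}$ with linear endpoints is
homotopic, with fixed endpoints, to a path of linear maps.

Let $\rho$ be a radial homeomorphism of $\R^n$ onto $B(0,2)$ which fixes
$\overline{B(0,1)}$ pointwise. The maps
$x\mapsto\bigl(g(a_s+r_s\rho(x))-g(a_s)\bigr)/r_s$ form a path in $\mathrm{Emb}$
from $Dg(a)\circ\rho$ to $Dg(b)\circ\rho$. Prolong it at both ends by deforming
$\rho$ to the identity without changing it on the unit ball. The continuous map
$e\mapsto G(e\circ\phi)$ takes the resulting path to $\gamma_g(a,b)$, and it
takes linear maps into $\cL$.
\end{proof}

\subsection{A loop of odd maps}
Let $\Sph^2=V\cap\Sph^{n-1}$ and let $D\subset\Sph^2$ be the closed cap of
angular radius $\frac12\arctan1$ around $v$. Choose a smooth map
$(z,t)\mapsto\kappa_t(z)$ from $\Sph^2\times[0,1]$ to $\Sph^2$ which equals
$(z,t)\mapsto z$ outside a compact subset of the interior of $D\times[0,1]$, and
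which differs from $(z,t)\mapsto z$ on this $3$-cell by the Hopf class in
$\pi_3(\Sph^2)$. We may assume that $-v$ is a regular value. For $z$ in the
hemisphere $\Sph_+:=\{z\in\Sph^{n-1}:\langle z,v\rangle\geq0\}$ write
$z=z_V+\pi z$ and set
$$
h^1_t(z):=\chi_0(|\pi z|)\,|z_V|\,\bigl(\kappa_t([z_V])-[z_V]\bigr),
$$
where $\chi_0$ is a smooth cutoff function which is $1$ near $0$ and vanishes
beyond $\frac14$. Extend $h^1_t$ to an odd, positively homogeneous map
$\R^n\to V$. It vanishes unless $|z^\perp|\leq|\langle z,v\rangle|$. We have
$z+h^1_t(z)\neq0$ for $z\neq0$, since $\pi(z+h^1_t(z))=\pi z$ and since this
vector is $|z|\kappa_t([z])$ for $z\in V$ with $\langle z,v\rangle\geq0$. Thus
$$
\omega_t(z):=[z+h^1_t(z)],\qquad 0\leq t\leq1,
$$
is a loop in $\G$ based at the identity.

\begin{lemma}\label{loop}
The loop $\omega$ is not freely homotopic in $\G$ to a loop in $\cL$.
\end{lemma}

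\begin{proof}
In $\Sph_+\times[0,1]$ the preimage of $-v$ under $\omega$ is the preimage of
$-v$ under $\kappa$, and its framing is extended by the directions of $V^\perp$.
So on this cell $\omega$ differs from the constant loop by the suspended Hopf
class $\eta$, which generates $\pi_n(\Sph^{n-1})\cong\Z_2$. The opposite
hemisphere contributes another $\pm\eta$. Hence $\omega$ is contractible in the
space of \emph{all} self-maps of $\Sph^{n-1}$. The generator of $\pi_1(SO(n))$ is
not contractible there, because the $J$-homomorphism
$\pi_1(SO(n))\to\pi_{n+1}(\Sph^n)$ is an isomorphism. A loop in $\cL$ homotopic
to $\omega$ consists of maps of degree one, so it would be contractible in $\cL$.
It remains to show that $\omega$ is not contractible in $\G$.

We use the fixed point index underlying \cite{BS}. Let $P=\Sph^{n-1}/\pm$. The
involution is free, so every loop $u$ in $\G$ can be approximated by a smooth one
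for which the equation $u_t(z)=-z$ holds transversally. Its solutions give a
closed $1$-manifold $Z\subset P\times\Sph^1$. The component of $u_t(z)$ tangent
to the sphere at $z$ is an odd vector field. Hence it defines a section of $TP$
near $Z$, with zero set $Z$. The derivative of this section yields
$TZ\oplus TP\cong TP\oplus\R$ over $Z$. Adding a complement of $TP$ in a trivial
bundle, we obtain a stable framing of $Z$. The same construction turns homotopies
into framed cobordisms. So the class of $Z$ in
$\Omega_1^{\rm fr}\cong\Z_2$ is a homotopy invariant, and it vanishes for the
constant loop.

For $\omega$, the manifold $Z$ can be identified with the set of solutions in the
interior of $\Sph_+\times[0,1]$, where $TP$ is trivial. On the boundary of this
cell $\omega_t(z)=z$, so the equation $\omega_t(z)=-[(1-s)z+sv]$ has no solutions
there for $0\leq s\leq1$. Therefore $Z$ is framed cobordant to the preimage of
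$-v$, whose class is $\eta\neq0$.
\end{proof}

We will need a thin version of $\omega$. For $0<\delta\leq1$ let
$A_\delta z:=\langle z,v\rangle v+\delta z^\perp$ and
$h_t:=A_\delta\circ h^1_t\circ A_\delta^{-1}$. The maps $h_t\colon\R^n\to V$ are
odd and positively homogeneous, $h_0=h_1=0$, and the loop $[z+h_t(z)]$ is
homotopic to $\omega$ (let $\delta$ increase to $1$). Moreover,
\begin{equation}\label{h}
\begin{gathered}
h_t=0\text{ outside }\cC(\delta),\qquad |h_t(z)^\perp|\leq C\delta|z|,\qquad
|z+h_t(z)|\geq C^{-1}\delta|z|,\\
h_t\text{ and }\partial_th_t\text{ are }(C/\delta)\text{-Lipschitz}.
\end{gathered}
\end{equation}

\subsection{Lipschitz flows}
Let $\cD$ be the group of time-one maps of bounded, compactly supported vector
fields $\nu(t,x)$ on $\R^n$ which are measurable in $t$ and uniformly Lipschitz
in $x$. If $\Theta_t$ is a compactly supported, uniformly bi-Lipschitz isotopy
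with $\Theta_0=\Id$, and the maps $\partial_t\Theta_t$ are uniformly Lipschitz,
then $\Theta_1\in\cD$.

\begin{lemma}\label{flows}
Every element of $\cD$ is a limit, uniformly and strongly in $W^{1,p}_{\rm loc}$,
of $C^\infty$ diffeomorphisms supported in any given neighborhood of the support
of its vector field.
\end{lemma}

\begin{proof}
Let $\Theta^\epsilon_t$ be the flows of the mollified fields $\nu^\epsilon$. They
are uniformly bi-Lipschitz and converge uniformly to the flow $\Theta_t$ of
$\nu$. Since $D\nu^\epsilon\to D\nu$ in $L^1$, it follows that
$D\nu^\epsilon(t,\Theta^\epsilon_t(x))\to D\nu(t,\Theta_t(x))$ in $L^1$. By
Gronwall's inequality for the linearized equation, $D\Theta^\epsilon_1-\Id$ is
Cauchy in $L^1$. It is bounded, so it is also Cauchy in $L^p$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We first show that strong convergence preserves twisting.

\begin{lemma}\label{stable}
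Let $q>m$ and let $f,g_j\in W^{1,q}(B(0,3),\R^n)$ be homeomorphisms with
$J_f\neq0$ a.e.\ and $\|g_j-f\|_{W^{1,q}}\leq2^{-j}$. Fix $\tau\in\R^n$ with
$|\tau|\leq\frac1{10}$. Then for a.e.\ $a\in B(0,1)$ and all $j\geq j(a)$, the
points $a$ and $b=a+\tau$ are regular for $f$ and $g_j$, and $g_j$ is twisted
between them if and only if $f$ is.
\end{lemma}

\begin{proof}
Put $\chi(y):=\min\{1,\max\{2-4|y|,0\}\}$ and $\theta_t(y):=y+t\chi(y)\tau$. Let
$Y_1:=Y\cap\overline{B(0,1)}$ and $X:=Y\cap\Sph^{n-1}$. Fix a unit vector
$y_*\notin Y$. The formula $c(y,s):=[(1-s)y+sy_*]$ defines a map of the cone
$\widehat X$ over $X$ into $\Sph^{n-1}$, which is the identity on the base $X$.
The set
$$
Z:=Y_1\cup\theta_1(Y_1)\cup c(\widehat X)\subset\overline{B(0,1)}
$$
is a finite union of Lipschitz images of $m$-dimensional balls.

Let $u_j:=g_j-f$. If $\xi$ is one of these Lipschitz maps, Morrey's inequality
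and Fubini's theorem give
$\int_{B(0,1)}\sup|u_j(a+\xi(\cdot))|^q\,da\leq C_{\xi,q}\|u_j\|_{W^{1,q}}^q$.
(This is clear for smooth functions and follows by mollification for $u_j$.)
Hence for a.e.\ $a$
\begin{equation}\label{unif}
u_j\to0\quad\text{uniformly on }a+Z.
\end{equation}
Next let $L$ be one of the subspaces that form $Y$. The maximal operator along
the planes parallel to $L$ is of weak type $(1,1)$, by Fubini's theorem. By the
Borel--Cantelli lemma, the maximal function of $|Du_j|^q$ along $L$ tends to zero
a.e. Morrey's inequality on these planes gives, for a.e.\ $x\in B(0,2)$,
\begin{equation}\label{cone}
\sup_{y\in Y_1\setminus\{0\}}\frac{|u_j(x+y)-u_j(x)|}{|y|}\to0 .
\end{equation}
The same inequality at Lebesgue points along $L$ shows that, at a.e.\ $x$, the
maps $f$ and $g_j$ are differentiable along $Y$ with derivatives $Df(x)$ and
$Dg_j(x)$. Also $Dg_j\to Df$ a.e. We fix $a$ such that \eqref{unif} holds, the
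statements about $x$ hold at $a$ and at $b$, and $J_f(a)J_f(b)\neq0$. Then $a$
and $b$ are regular for $f$, and for $g_j$ with $j$ large.

The map $\theta_t-\Id$ is $\frac25$-Lipschitz, so by \eqref{phi}
$$
\Phi_{r,t}:=a+\theta_t(r\phi),\qquad 0<r\leq1,\ 0\leq t\leq1,
$$
is a probe. We have $\Phi_{r,0}=a+r\phi$, and $\Phi_{r,1}=b+r\phi$ for
$r\leq\frac14$. We compute $\gamma_f$ and $\gamma_{g_j}$ along three legs: first
$r$ increases from $0$ to $1$ with $t=0$, then $t$ increases to $1$ with $r=1$,
and finally $r$ decreases to $0$ with $t=1$. Put $g^s:=(1-s)f+sg_j$.

On the first and the third leg the quantity
$r^{-1}\bigl(f(\Phi_{r,t}(z))-f(\Phi_{r,t}(-z))\bigr)$ extends continuously to
$r=0$ and does not vanish. By \eqref{unif} and \eqref{cone}, the same quantity
for $u_j$ tends to zero uniformly. So for large $j$ the maps
$G(g^s\circ\Phi_{r,t})$ form a homotopy on these legs, and at $r=0$ they belong
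to $\cL$.

The second leg sweeps out a set of dimension $m+1$, on which we have no
estimates. Here we extend the homotopy by topological means. Let
$T:=(Y\cap\overline{B(0,\frac12)})\times[0,1]$, and let $T_0$ consist of those
$(y,t)\in T$ for which $|y|=\frac12$ or $t\in\{0,1\}$. Since
$|\theta_t(y)|\leq\frac35$ on $T$, the formula
$$
R_u(y,t,x):=\bigl[u(a+\theta_t(y))-u(a+c(x))\bigr]
$$
defines a map $T\times\widehat X\to\Sph^{n-1}$ for $u=f$ and for $u=g_j$. By
\eqref{unif}, for large $j$ it also defines $R_{g^s}$ on $T_0\times\widehat X$
for all $s\in[0,1]$. Together these give a map
$$
P_0\times\widehat X\to\Sph^{n-1},\qquad\text{where }
P_0:=(T\times\{0,1\})\cup(T_0\times[0,1])\subset P:=T\times[0,1].
$$
The pair $(P,P_0)$ is a CW pair of dimension $m+2\leq n-1$, and $\Sph^{n-1}$ is
$(n-2)$-connected. Thus the map extends over $P\times\{o\}$, where $o$ is the
vertex of $\widehat X$. It then extends over $P\times\widehat X$, because this
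space retracts onto $(P_0\times\widehat X)\cup(P\times\{o\})$. We have obtained a
homotopy from $R_f$ to $R_{g_j}$ which equals $R_{g^s}$ on $T_0\times\widehat X$.

If $z\in\Sigma$ and $|\phi(z)|\leq\frac12$, then $\phi(-z)\in X$ and
$$
G(u\circ\Phi_{1,t})(z)=R_u(\phi(z),t,\phi(-z)).
$$
For such $z$ we use the homotopy just constructed, and for $-z$ we use its
negative. For the remaining $z$ both points $\Phi_{1,t}(\pm z)$ lie in $a+Y_1$
and do not depend on $t$, and we use $g^s$. These definitions agree on the
overlaps, and they agree with the homotopies on the other two legs. Hence
$\gamma_f(a,b)$ and $\gamma_{g_j}(a,b)$ are homotopic with endpoints moving in
$\cL$.
\end{proof}

Our next aim is to realize $\omega$ by an isotopy. For a large integer $N$
consider the Cantor set
$$
E:=\Bigl\{(N-1)\sum_{j\geq1}\epsilon_jN^{-j}:\ \epsilon_j\in\{0,1\}\Bigr\}
\subset[0,1],
$$
which contains $0$ and $1$. For $x\in[0,1]^n$ put $I(x):=\{i:x_i\in E\}$, and
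define the Menger compactum
$$
M:=\{x\in[0,1]^n:\ \#I(x)\geq n-k\}.
$$

\begin{lemma}\label{genpos}
There are $c\in(0,\frac1{10})$ and $C$ such that the following holds for all
sufficiently large $N$.
\begin{enumerate}[\rm(a)]
\item If $x,y\in M$ and $x-y\in\cC(c)$, then $\#(I(x)\cap I(y))\leq1$.
\item There are no three points of $M$ with all differences in $\cC(c)$.
\item If $x,y,y'\in M$ and $x-y,\,x-y'\in\cC(\epsilon)$ with $\epsilon\leq c/2$,
then $|y-y'|\leq C\epsilon|x-y|$.
\item If $x,y,x'\in M$, $x-y\in\cC(c)$, $r=|x-y|$ and $|x-x'|\leq cr$, then
$$
|x-x'|\leq C\bigl(|\pi(x-x')|+r/N\bigr).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Looking at the first digit where two points of $E$ differ, we see that
\begin{equation}\label{lacunary}
\text{every nonzero $s\in E-E$ satisfies }(1-\tfrac2N)N^{-l}\leq|s|\leq N^{-l}
\text{ for some integer }l .
\end{equation}
Let $z\in\cC(c)$ and let $z',z''$ be within $c|z|$ of $z$. If $c$ is small, then
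by (V1) all their coordinates have size at least $c_1|z|$, where
$c_1:=\frac12\min v_i$, and $|z'_i|/|z''_j|$ is close to $v_i/v_j$. For $i\neq j$
and large $N$ this ratio is not close to any integer power of $N$. Therefore
\begin{equation}\label{oneindex}
z'_i\in E-E\text{ and }z''_j\in E-E\quad\Longrightarrow\quad i=j .
\end{equation}
We also require that $c<c_1/2$.

Part (a) follows from \eqref{oneindex}. For three points as in (b) it would give
$n\geq3(n-k)-3$, contrary to \eqref{numbers}. In (c) we may assume $y\neq y'$.
Then $y-y'\notin\cC(c)$ by (b), so
$$
c|y-y'|\leq|(y-y')^\perp|\leq\epsilon\bigl(2|x-y|+|y-y'|\bigr),
$$
and (c) follows.

To prove (d), put $\xi:=x-x'$. By \eqref{oneindex}, applied to $x-y$ and $x'-y$,
the set $I(y)$ meets $I(x)\cup I(x')$ in $s\leq1$ indices. Hence
$$
\#(I(x)\cap I(x'))\geq2(n-k)-(k+s)\geq4-s .
$$
Choose $J\subset I(x)\cap I(x')$ with $4-s$ elements. The coordinates of the
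subvector $\xi_J$ belong to $E-E$, and $|\xi|\leq C(|\pi\xi|+|\xi_J|)$ by (V2).
So it is enough to estimate $\xi_J$.

If $s=1$, then some coordinate of $x-y$ or $x'-y$ lies in $E-E$. By
\eqref{lacunary} there is $l$ with $c_1r\leq N^{-l}\leq4r$. The coordinates of
$\xi_J$ have size at most $cr<N^{-l}/2$. By \eqref{lacunary} again, they have
size at most $N^{-l-1}\leq4r/N$.

If $s=0$ and $\xi_J\neq0$, then \eqref{lacunary} gives
$\xi_J=N^{-l}(\sigma+O(1/N))$ for some $l$ and some nonzero
$\sigma\in\{-1,0,1\}^4$. By (V3), the distance from $\xi_J$ to the projection of
$V$ is at least $C^{-1}|\xi_J|$ for large $N$. This distance is at most
$|\pi\xi|$.
\end{proof}

\begin{lemma}\label{isotopy}
For a suitable $N$ there is a continuous, compactly supported vector field with
values in $V$, uniformly Lipschitz in space, whose flow $F_t$, $0\leq t\leq1$,
has the following properties.
\begin{enumerate}[\rm(a)]
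\item $F_1=\Id$ on $M$, and $F_t=\Id$ on $E^n$ for all $t$.
\item If $\Theta\colon\Sigma\to M$ is continuous and $\Theta(z)\neq\Theta(-z)$
for all $z$, then the loops $t\mapsto G(F_t\circ\Theta)$ and
$t\mapsto\omega_t\circ G(\Theta)$ are homotopic in $\G$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first choose $\delta$ in \eqref{h} small, depending on the constants of Lemma
\ref{genpos}, and then $N$ large, depending on $\delta$. The constants $C$ below
are independent of both.

Call $(x_0,y_0)\in M\times M$ a \emph{crossing} of length $r_0:=|x_0-y_0|$ if
$$
x_0-y_0\in\cC(\delta),\qquad\langle x_0-y_0,v\rangle>0,\qquad
|\pi(x_0-y_0)|\leq r_0/N .
$$
All coordinates of $x_0-y_0$ are then positive. For $x\in M$ define
$$
\psi_{x_0,y_0}(x):=
\begin{cases}
\max\{1-N|\pi(x-x_0)|/r_0,\,0\}&\text{if }|x-x_0|\leq cr_0,\\
0&\text{otherwise}.
\end{cases}
$$
We say that the crossing is \emph{active at} $x$ if $\psi_{x_0,y_0}(x)>0$. In
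this case Lemma \ref{genpos}\,(d) gives
\begin{equation}\label{active}
|x-x_0|\leq Cr_0/N,\qquad\text{and hence}\qquad
x-y_0\in\cC(2\delta),\quad\langle x-y_0,v\rangle>0 .
\end{equation}
In particular the support of $\psi_{x_0,y_0}$ lies well inside $B(x_0,cr_0)$, so
$r_0\psi_{x_0,y_0}$ is $N$-Lipschitz on $M$. Put
$$
\zeta(x):=\sup_{(x_0,y_0)}\psi_{x_0,y_0}(x)\,(x_0-y_0),\qquad
w_t(x):=h_t(\zeta(x)),
$$
where the supremum is taken in each coordinate over all crossings, and
$\zeta(x)=0$ if none is active at $x$. The maps $w_t,\partial_tw_t\colon M\to V$
are Lipschitz, uniformly in $t$, and $w_0=w_1=0$. By \eqref{active} and Lemma
\ref{genpos}\,(a), no crossing is active at a point of $E^n$, so $w_t=0$ on $E^n$.

We claim that for all distinct $x,y\in M$ and all $s,t\in[0,1]$, with $z:=x-y$,
\begin{equation}\label{claim}
|\Xi|\geq N^{-2}|z|,\qquad\text{where}\quad
\Xi:=z+s\bigl(w_t(x)-w_t(y)\bigr)+(1-s)h_t(z).
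\end{equation}
Since $\pi\Xi=\pi z$, we may assume that $|\pi z|\leq N^{-2}|z|$. If
$h_t(z)\neq0$, then $(x,y)$ or $(y,x)$ is a crossing, active at its first point.
So if no crossing is active at $x$ or $y$, then $\Xi=z$. Otherwise choose a
crossing $(x_0,y_0)$, active at $x$ or $y$, whose length $r_0$ is at least half
of the supremum of the lengths of all such crossings. Exchanging $x$ and $y$ only
changes the sign of $\Xi$, so we may assume that it is active at $x$. There are
three cases.

\emph{Case 1: $|y-x_0|\leq cr_0$.} Then $|\pi(y-x_0)|\leq2r_0/N$, so
$|y-x_0|\leq Cr_0/N$ by Lemma \ref{genpos}\,(d). Thus $x-y_0$ and $y-y_0$ both
lie in $\cC(2\delta)$, and $|z|\leq Cr_0/N$. Let $(x_1,y_1)$ be any crossing
active at $x$ or $y$, of length $r_1$. By \eqref{active} and Lemma
\ref{genpos}\,(c) we have $|y_1-y_0|\leq C\delta r_0$. Hence $r_1\geq r_0/2$, and
both $x$ and $y$ lie in $B(x_1,cr_1)$. On this ball $\psi_{x_1,y_1}$ depends only
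on the projection $\pi$. It follows that $|\zeta(x)-\zeta(y)|\leq CN|\pi z|$, and
so
$$
|w_t(x)-w_t(y)|\leq\frac{C}{\delta N}|z|\leq\frac12|z| .
$$
Moreover $h_t(z)=0$. Indeed, if $z\in\cC(\delta)$, then Lemma \ref{genpos}\,(c)
would give $|y-y_0|\leq C\delta r_0$, which is false. Hence $|\Xi|\geq|z|/2$.

\emph{Case 2: $|y-y_0|\leq cr_0$.} Then $|\pi(y-y_0)|\leq3r_0/N$. Lemma
\ref{genpos}\,(d), applied to $y_0,x_0,y$, gives $|y-y_0|\leq Cr_0/N$. Therefore
$z=x_0-y_0+O(r_0/N)\in\cC(2\delta)$.

No crossing $(x_1,y_1)$ is active at $y$. Otherwise $y-x$ and $y-y_1$ would both
lie in $\cC(2\delta)$ and point in opposite directions, contradicting Lemma
\ref{genpos}\,(c). So $w_t(y)=0$.

If $(x_1,y_1)$ is active at $x$, then $|y_1-y_0|\leq C\delta r_0$ by Lemma
\ref{genpos}\,(c). Since $r_1\leq2r_0$, we have $|\pi(y_1-y_0)|\leq Cr_0/N$, and
Lemma \ref{genpos}\,(d) improves the bound to $|y_1-y_0|\leq Cr_0/N$. Thus
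$x_1-y_1=z+O(r_0/N)$ for all these crossings. The coordinates of $z$ are
positive, so
$$
\zeta(x)=\vartheta z+O(r_0/N),\qquad\text{where }
\vartheta:=\sup\psi_{x_1,y_1}(x)\in(0,1].
$$
If $h_t(z)\neq0$, then $(x,y)$ is a crossing and $\vartheta=1$. In any case
$\vartheta h_t(z)=h_t(z)$, and \eqref{h} yields
$$
|\Xi|\geq|z+h_t(z)|-\frac{C}{\delta N}|z|
\geq\Bigl(\frac\delta C-\frac{C}{\delta N}\Bigr)|z|\geq N^{-2}|z| .
$$

\emph{Case 3: $|y-x_0|>cr_0$ and $|y-y_0|>cr_0$.} By Lemma \ref{genpos}\,(b)
there is $y'\in\{x_0,y_0\}$ with $y-y'\notin\cC(c)$. We have
$|y-y'|\geq C^{-1}(r_0+|z|)$, while $|(x-y')^\perp|\leq C\delta r_0$ by
\eqref{active}. Hence $|z^\perp|\geq C^{-1}(r_0+|z|)$. The choice of $(x_0,y_0)$
gives $|\zeta(x)|+|\zeta(y)|\leq Cr_0$, so
$|\Xi^\perp-z^\perp|\leq C\delta(r_0+|z|)$ by \eqref{h}. Thus
$|\Xi|\geq C^{-1}|z|$, and \eqref{claim} is proved.

By \eqref{claim} with $s=1$, the maps $e_t:=\Id+w_t$ are uniformly bi-Lipschitz
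on $M$. So the maps $\partial_tw_t\circ e_t^{-1}$ are $L$-Lipschitz on $e_t(M)$
for some $L$. In an orthonormal basis of $V$, we extend their components to
$\R^n$ by the formula
$$
\nu_i(t,x):=\min_{y\in M}\bigl(\partial_tw_{t,i}(y)+L|x-e_t(y)|\bigr),
$$
and we multiply $\nu$ by a cutoff function which is $1$ on $\bigcup_te_t(M)$. The
flow of this field satisfies $F_t=e_t$ on $M$, which gives (a). Finally, apply
\eqref{claim} with $x=\Theta(z)$ and $y=\Theta(-z)$. As $s$ varies, $[\Xi]$ is a
homotopy in $\G$ from the loop $G(F_t\circ\Theta)$ to the loop
$[\Id+h_t]\circ G(\Theta)$. The latter is homotopic to
$\omega_t\circ G(\Theta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We construct $f$ as a compactly supported homeomorphism of $\R^n$, and later
rescale it into $\Omega$. We fix $N$ and $F_t$ from Lemma \ref{isotopy} and write
$F:=F_1$.

\step{1}{A triangulation and the squeezing maps.}
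Fix a Cantor set $\Gamma_0\subset(0,1)$ of positive measure which contains no
dyadic rational. Put $\Gamma:=\Gamma_0^n$, $U:=\R^n\setminus\Gamma$ and
$Q_0:=[0,1]^n$. Let $\cW$ be the Whitney decomposition of $U$, formed by the
maximal closed dyadic cubes $Q$ with $\dist(Q,\Gamma)\geq\diam Q$. Touching cubes
have comparable sizes.

For $x\in U$ take a smallest cube of $\cW$ which contains $x$, and call its
relatively open face containing $x$ a \emph{cell}. (The interior of the cube
counts as a face.) Since dyadic cubes are nested, the cells form a partition of
$U$, and the boundary of a cell consists of boundedly many cells of lower
dimension and comparable size. Coning inductively from the centers of the cells,
we obtain a locally finite triangulation $\cT$ of $U$ with finitely many shapes
of simplices. Let $K$ be the union of the cells of dimension at most $k$.

Each $n$-simplex $\Delta$ has vertices $a_0,\dots,a_n$, where $a_i$ is the center
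of an $i$-dimensional cell. We denote by $\Delta^-\subset K$ the face spanned by
$a_0,\dots,a_k$, and by $\Delta^+$ the opposite face, of dimension $n-k-1$. Let
$\beta_i$ be the barycentric coordinates in $\Delta$ and let
$\beta:=\beta_0+\dots+\beta_k$.

Assign to each vertex $a$ a \emph{weight} $\mu(a)\in(0,1]$, with $\mu(a)=1$
whenever $a\in K$ or $a\notin Q_0$. Define
$$
\Psi:=\frac{\sum_{i=0}^n\mu(a_i)\beta_ia_i}{\sum_{i=0}^n\mu(a_i)\beta_i}
\quad\text{on }\Delta,\qquad
\Psi_*:=\frac1\beta\sum_{i=0}^k\beta_ia_i\quad\text{on }\Delta\setminus\Delta^+,
$$
and let both maps be the identity on $\Gamma$. The map $\Psi$ is a compactly
supported homeomorphism of $\R^n$. It preserves every simplex and is locally
bi-Lipschitz on $U$. As the weights at the vertices of $\Delta^+$ tend to zero,
$\Psi$ converges to $\Psi_*$ in $C^1$ on compact subsets of
$\Delta\setminus\Delta^+$. Differentiation gives
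\begin{equation}\label{DPsi}
|D\Psi|\leq C/\beta\quad\text{and}\quad|D\Psi_*|\leq C/\beta\qquad\text{on }\Delta .
\end{equation}
In the coordinates $x=\beta y+(1-\beta)y'$, $y\in\Delta^-$, $y'\in\Delta^+$, the
volume element is proportional to $\beta^k(1-\beta)^{n-k-1}\,d\beta\,dy\,dy'$.
Since $p<k+1$, we get for every Borel function $\rho\geq0$ on $\Delta^-$
\begin{equation}\label{join}
\int_\Delta\beta^{-p}\,\rho(\Psi_*(x))\,dx
\leq\frac{C|\Delta|}{\cH^k(\Delta^-)}\int_{\Delta^-}\rho\,d\cH^k .
\end{equation}

In Step 7 we will also use a truncated version. Let $\cW_j$ consist of the cubes
of $\cW$ of side greater than $2^{-j}$, together with the dyadic cubes of side
$2^{-j}$ not contained in them. The same construction gives a triangulation
$\cT_j$ of $\R^n$, which agrees with $\cT$ outside the $C2^{-j}$-neighborhood of
$\Gamma$ and for which \eqref{DPsi} and \eqref{join} hold. The $k$-dimensional
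cells of $\cW_j$ have closures disjoint from $\Gamma$, and they are unions of
cells of $\cW$.

\step{2}{Moving the skeleton into the Menger compactum.}
Let $E_0$ consist of $\Gamma_0$ and of those coordinates of vertices of cubes in
$\cW$ which lie in $[0,1]$. These coordinates accumulate only at $\Gamma_0$, so
$E_0$ is compact and nowhere dense. It is contained in a Cantor subset of $[0,1]$
with the endpoints $0$ and $1$. Hence there is an increasing homeomorphism
$\lambda$ of $\R$, equal to the identity outside $(0,1)$, with
$\lambda(E_0)\subset E$.

The product map $\lambda^{\times n}$ takes cells to rectangular boxes. Let
$\Lambda$ be affine on each simplex of $\cT$ and send the center of each cell to
the center of its box, and let $\Lambda=\lambda^{\times n}$ on $\Gamma$. Then
$\Lambda$ maps each cell onto its box. It is a homeomorphism of $\R^n$, locally
bi-Lipschitz on $U$, and it has compact support because $\lambda$ fixes the
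integers. Applying the same construction to $(1-s)\Id+s\lambda$ shows that
$(1-s)\Id+s\Lambda$ is an isotopy. By the choice of $\lambda$,
\begin{equation}\label{into}
\Lambda(K\cap Q_0)\subset M\qquad\text{and}\qquad\Lambda(\Gamma)\subset E^n .
\end{equation}
Thus $\Lambda^{-1}\circ F\circ\Lambda$ fixes $(K\cap Q_0)\cup\Gamma$ pointwise
and is locally bi-Lipschitz on $U$.

\step{3}{Control of the derivative near the skeleton.}
The last map is only Lipschitz, so its derivatives in the directions of $K$ may
be large near $K$. We correct this by a contraction along $V$.

Let $\sigma\subset Q_0$ be a $k$-dimensional cell and put
$\sigma':=\Lambda(\sigma)$. By (V2) there is an affine projection $P$ along $V$
onto an $(n-3)$-dimensional plane containing $\sigma'$. Given a compact set
$S\subset\sigma'$ and numbers $\epsilon\in(0,1)$ and $r>0$, put
$$
\Pi_\sigma(x):=Px+\vartheta(x)(x-Px),\qquad
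\vartheta(x):=\min\Bigl\{1,\max\Bigl\{\epsilon,\frac{\dist(Px,S)+|x-Px|}{r}\Bigr\}\Bigr\}.
$$
This map fixes $\sigma'$, and it is increasing along the rays of each fiber of
$P$. Therefore it is bi-Lipschitz, and so are the maps $(1-s)\Id+s\Pi_\sigma$,
uniformly in $s\in[0,1]$. Its Lipschitz constant has a bound independent of $S$,
$\epsilon$ and $r$. We take $r$ so small that its support lies in the open star
of the center of $\sigma'$ in the triangulation $\Lambda(\cT)$. These stars are
pairwise disjoint, and each meets $\Lambda(K)$ only in its own $\sigma'$. So the
maps $\Pi_\sigma$ combine to a homeomorphism $\Pi$ of $\R^n$, and
$\Pi_s:=(1-s)\Id+s\Pi$ is an isotopy which fixes $\Lambda(K\cup\Gamma)$. Set
$$
H:=\Lambda^{-1}\circ\Pi\circ F\circ\Lambda .
$$
This map fixes $(K\cap Q_0)\cup\Gamma$ pointwise and is locally bi-Lipschitz on
$U$. Its local Lipschitz constants have bounds independent of all the sets $S$
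and numbers $\epsilon,r$.

For $y\in\sigma$ define
$$
\cE(y):=\lim_{\rho\to0}\ \esssup_{x\in B(y,\rho)}\
\max\{|DH(x)\xi|:\ |\xi|=1,\ \xi\text{ parallel to }\sigma\}.
$$
Then $\cE\leq L_\sigma$ on $\sigma$, where $L_\sigma$ is independent of our
choices. Suppose that $y$ is interior to a $k$-simplex in $\sigma$ and that
$\Lambda(y)\in S$. Since $F-\Id$ has values in $V$ and $F$ fixes $\Lambda(y)$, we
have $\Pi\circ F=P+\epsilon(F-P)$ near $\Lambda(y)$. For $\xi$ parallel to
$\sigma$, the vector $\xi':=D\Lambda\,\xi$ is constant near $y$ and parallel to
$\sigma'$, and $D\Lambda^{-1}\xi'=\xi$ near $\Lambda(y)$. The chain rule gives
$\cE(y)\leq1+C_\sigma\epsilon$. Taking $S$ large and $\epsilon$ small, we achieve
that
\begin{equation}\label{tangential}
\int_\sigma\cE^p\,d\cH^k\leq2^p\,\cH^k(\sigma)
\end{equation}
for every $k$-dimensional cell $\sigma\subset Q_0$. By summation,
\eqref{tangential} holds for the $k$-dimensional cells of $\cW_j$ in $Q_0$ as
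well. From now on $H$ is fixed.

Let $\Delta\subset Q_0$ be an $n$-simplex of $\cT$ or of $\cT_j$, and let
$\widetilde H$ be a Lipschitz map on $\Delta$ which agrees with $H$ near
$\Delta^-$. We claim that
\begin{equation}\label{energy}
\int_\Delta|D(\widetilde H\circ\Psi)|^p\leq C|\Delta|
\end{equation}
whenever the weights at the vertices of $\Delta^+$ are below a threshold
depending on $\Delta$ and $\widetilde H$. The constant $C$ does not depend on
$\Delta$, $\widetilde H$ or $j$.

Indeed, let these weights tend to zero along any sequence. By \eqref{DPsi} the
integrands are dominated by a multiple of the integrable function $\beta^{-p}$.
The range of $D\Psi_*$ is parallel to $\Delta^-$, so the upper limit of the
integrands is at most $C\beta^{-p}(\cE\circ\Psi_*)^p$ a.e. The face $\Delta^-$
occupies a definite portion of its cell. Hence Fatou's lemma, \eqref{join} and
\eqref{tangential} prove the claim.

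\step{4}{The definition of $f$ and the proof of {\rm(i)}.}
For each $n$-simplex $\Delta\subset Q_0$ of $\cT$ we choose two relative
neighborhoods in $\Delta$. First, since $H=\Id$ on $\Delta^-$, there is a convex
neighborhood $O_\Delta$ of $\Delta^-$ on which $|H(x)-x|\leq\diam\Delta$. Second,
the closed set $\Delta^+-Y$ has dimension at most $n-k-1+m\leq n-1$. So there is
an open neighborhood $B_\Delta$ of $\Delta^+$ with
\begin{equation}\label{bad}
|\{a\in Q_0:\ (a+Y)\cap B_\Delta\neq\emptyset\}|\leq|\Delta| .
\end{equation}
Each vertex belongs to finitely many simplices. We can therefore fix weights so
small that, for every such $\Delta$, they are below the threshold in
\eqref{energy} for $\widetilde H=H$ and
$\Psi(\Delta\setminus B_\Delta)\subset O_\Delta$. Define
$$
f:=H\circ\Psi .
$$

This is a compactly supported homeomorphism of $\R^n$ which fixes $\Gamma$
pointwise and is locally bi-Lipschitz on $U$. Summing \eqref{energy} we get
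$\int_U|Df-\Id|^p<\infty$. Let $u$ be a coordinate of $f-\Id$. It is continuous
and vanishes on $\Gamma$, so the truncations
$\operatorname{sgn}(u)\max\{|u|-\epsilon,0\}$ vanish near $\Gamma$. They are
bounded in $W^{1,p}(\R^n)$ and converge to $u$. Hence $f-\Id\in W^{1,p}$, and
$Df=\Id$ a.e.\ on $\Gamma$. On $U$ the map $f$ is locally bi-Lipschitz and sense
preserving, so $J_f>0$ a.e.\ there as well.

\step{5}{The map $f$ is twisted.}
Let $H_t$ be the isotopy from $\Id$ to $H$ which runs first through the maps
$\Lambda^{-1}\circ F_s\circ\Lambda$ and then through the maps
$\Lambda^{-1}\circ\Pi_s\circ F\circ\Lambda$. Let $f_t$ be the isotopy from $\Id$
to $f$ in which we first lower the weights from $1$ to their final values and
then run through $H_t\circ\Psi$. Fix a closed ball $B\supset Q_0$ which contains
the supports of all these maps. We show that \emph{for a.e.\ $a\in\Gamma$ and
every $b\notin B$, the map $f$ is twisted between $a$ and $b$.}

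By \eqref{bad} and the Borel--Cantelli lemma, for a.e.\ $a\in\Gamma$ the cone
$a+Y$ meets only finitely many of the sets $B_\Delta$. Fix such a point $a$ which
is also a point of density of $\Gamma$. Near $a$ the cone meets none of the sets
$B_\Delta$, so the maps $\Psi^s:=(1-s)\Psi+s\Psi_*$ are defined and continuous on
this part of the cone. If $x$ lies there and $x\in\Delta$, then
$\Psi^s(x)\in O_\Delta$. Consequently, uniformly in $s\in[0,1]$,
\begin{equation}\label{close}
|\Psi^s(x)-x|+|H(\Psi^s(x))-x|\leq3\dist(x,\Gamma)=o(|x-a|)
\quad\text{as }x\to a,\ x\in a+Y.
\end{equation}
In particular $a$ is a regular point of $f$ with derivative $\Id$, and
$\gamma_f(a,b)$ is a loop based at the identity.

Fix a small $r>0$ and let $\Phi:=a+r\phi$. The loop $\gamma_f(a,b)$ consists of a
path in $\cU$, followed by the path $s\mapsto G(f\circ(\Phi+s(b-a)))$,
$0\leq s\leq1$, and by a constant path. The map
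$$
(s,t)\mapsto G\bigl(f_t\circ(\Phi+s(b-a))\bigr)
$$
equals the identity element of $\G$ when $t=0$ and when $s=1$. Hence the reverse
of $\gamma_f(a,b)$ is homotopic to the path $t\mapsto G(f_t\circ\Phi)$, closed up
inside the contractible set $\cU$.

While the weights are being lowered, every point stays in its simplex, so this
path stays in $\cU$. Its remaining part is $t\mapsto G(H_t\circ\Psi\circ\Phi)$.
We deform this part through the paths $t\mapsto G(H_t\circ\Psi^s\circ\Phi)$. By
\eqref{close} they are well defined and their endpoints stay in $\cU$. At $s=1$
we arrive at $G(H_t\circ\Theta)$, where $\Theta:=\Psi_*\circ\Phi$ has values in
$(K\cap Q_0)\cup\Gamma$. By \eqref{into}, the map $\Lambda\circ\Theta$ has values
in $M$, and these values are fixed by $F$ and by $\Pi_s$. So we have arrived at
the loop
$$
t\mapsto G(\Lambda^{-1}\circ F_t\circ\Lambda\circ\Theta).
$$
Since $\Lambda^{-1}$ is isotopic to the identity, this loop is freely homotopic
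to $G(F_t\circ\Lambda\circ\Theta)$. By Lemma \ref{isotopy}\,(b) it is then freely
homotopic to $\omega_t\circ G(\Lambda\circ\Theta)$. Finally,
$G(\Lambda\circ\Theta)$ can be joined in $\G$ to $G(\Theta)\in\cU$, and hence to
the identity. Thus the reverse of $\gamma_f(a,b)$ is freely homotopic to
$\omega$. By Lemma \ref{loop}, $f$ is twisted between $a$ and $b$.

\step{6}{The proof of {\rm(iii)}.}
We choose coordinates so that $\overline{B(0,3)}\subset\Omega$. After conjugating
$f$ by a translation and a dilation, we may assume that
$B\subset B(0,\frac1{40})$. This does not affect the conclusions of Steps 4 and
5. Fix $\tau$ with $|\tau|=\frac1{10}$. Then $a+\tau\notin B$ for all
$a\in\Gamma$.

Suppose that homeomorphisms $g_j$, differentiable a.e., converge to $f$ in
$W^{1,q}_{\rm loc}(\Omega,\R^n)$ with $q>m$. After passing to a subsequence we
can apply Lemma \ref{stable}. Since $|\Gamma|>0$, there is a point $a\in\Gamma$
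for which the conclusions of that lemma and of Step 5 hold, and such that all
$g_j$ are differentiable at $a$ and at $a+\tau$. For large $j$ the map $g_j$ is
then twisted between these two points. This contradicts Lemma \ref{untwisted}.

\step{7}{The proof of {\rm(ii)}.}
We return to the original scale. All maps and vector fields in this step are
supported in a ball independent of $j$, and we may assume that this ball is $B$.

Let $\Lambda_i$ be constructed from $\cT_i$ in the same way as $\Lambda$ was
constructed from $\cT$. Let $\Pi^i$ be composed of the finitely many maps
$\Pi_\sigma$ with $\diam\sigma\geq2^{-i}$. The linear isotopies from Steps 2 and
3 show that $\Lambda_i,\Pi^i\in\cD$, and clearly $F\in\cD$. So the maps
$\Lambda_i^{-1}\circ\Pi^i\circ F\circ\Lambda_i$ belong to $\cD$. Outside any
given neighborhood of $\Gamma$ they agree with $H$ once $i$ is large.

Let $j$ be large. Call an $n$-simplex of $\cT_j$ \emph{old} if it is disjoint
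from the $C2^{-j}$-neighborhood of $\Gamma$ mentioned in Step 1, so that it is
also a simplex of $\cT$, and \emph{new} otherwise. The new simplices lie in
$Q_0$. Choose $H^j\in\cD$ of the above form which agrees with $H$ on all old
simplices and near $\Delta^-$ for all new simplices $\Delta$. On the vertices of
the old simplices start with the weights from Step 4. Then choose or lower the
weights at the vertices of $\Delta^+$, for all new $\Delta$, so that
\eqref{energy} holds on $\Delta$ with $\widetilde H=H^j$. This does not spoil
\eqref{energy} on the old simplices. Let $\Psi^{(j)}$ be the squeezing map of
$\cT_j$ with these weights. Lowering the weights linearly from $1$ shows that
$\Psi^{(j)}\in\cD$.

The maps $f^j:=H^j\circ\Psi^{(j)}$ belong to $\cD$, and $\int_B|Df^j|^p$ is
bounded by \eqref{energy}. They agree with $f$ outside neighborhoods of $\Gamma$
which shrink to $\Gamma$. The boundaries of dyadic cubes do not meet $\Gamma$. So
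for fixed $l$ and large $j$, the homeomorphisms $f^j$ and $f$ agree on the
boundaries of all dyadic cubes of side $2^{-l}$, and therefore map each of these
cubes onto the same set. Hence $f^j\to f$ uniformly, and thus also weakly in
$W^{1,p}$. By Lemma \ref{flows} we may replace each $f^j$ by a $C^\infty$
diffeomorphism which is within $1/j$ of it, both uniformly and in $W^{1,p}$.
Rescaling as in Step 6 completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{generic}]
The set in question is closed. If it had nonempty interior, this interior would
contain a diffeomorphism $g$. After a $C^1$-small change near one point, we may
assume that $g$ agrees with an invertible affine map $A$ on a ball
$B'\subset\Omega$. Let $f$ be given by Theorem \ref{main} for the domain $B'$.
Let $f_\epsilon$ be its conjugate by the dilation with factor $\epsilon$ about
the center of $B'$, extended by the identity. Then
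$\|Df_\epsilon-\Id\|_{L^p}^p=\epsilon^n\|Df-\Id\|_{L^p}^p$, so
$g\circ f_\epsilon\to g$ in $W^{1,p}$. For small $\epsilon$ there would thus be
diffeomorphisms $g_j$ converging strongly to $g\circ f_\epsilon$. Then
$A^{-1}\circ g_j\to f_\epsilon$ in $W^{1,p}(B')$, which after rescaling
contradicts Theorem \ref{main}\,(iii).
\end{proof}

\end{document}
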